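\documentclass[12pt,a4paper,leqno]{amsart}
\usepackage{amssymb,mathtools,mathrsfs,enumitem}
\usepackage[margin=1in]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\cC}{\mathscr{C}}
\newcommand{\cS}{\mathscr{S}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\Per}{\operatorname{Per}}
\newcommand{\PV}{\mathrm{P.V.}}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title{Nonlocal minimal surfaces on one side of a cone}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We classify the entire nonlocal minimal surfaces lying on one side of a nonlocal minimal cone that is smooth away from its vertex. They exist exactly when the cone is minimising from that side, and they are then the dilates of a single smooth radial graph. The surfaces are not assumed to be minimising, stable, regular or of controlled growth, and the dimension and the fractional order are arbitrary. For a flat cone this is the half-space theorem of Cozzi and Thompson. We deduce a one-sided curvature estimate near conical singularities.
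\end{abstract}

\maketitle

\section{Introduction}

\subsection{Minimal surfaces on one side of a cone}
By the half-space theorem of Hoffman and Meeks~\cite{HM90}, a connected proper minimal surface in a half-space of $\R^3$ is a plane. A half-space is the simplest minimal cone, and the planes inside it are the dilates of any one of them. For singular cones the role of these planes is taken by the following foliation.

\begin{thm}[Hardt and Simon~\cite{HS85}] \label{thm:HS}
Let $\cC\subset\R^n$ be an open perimeter-minimising cone whose boundary is smooth away from the origin. Then $\cC$ contains a smooth minimising boundary whose dilates foliate $\cC$, and every minimising boundary contained in $\cC$ is one of these dilates.
\end{thm}

The uniqueness statement fails for minimal hypersurfaces that are not minimising: a half-space of $\R^n$ contains catenoids as soon as $n\ge4$. Its extensions therefore keep some further hypothesis. Simon~\cite{S21} assumes strict stability and finite density at infinity. Edelen and Sz\'ekelyhidi~\cite{ES23} assume that this density is less than twice that of the cone. Both works also cover cylindrical cones. For obstructions caused by unstable cones, see~\cite{CCF18}. We show that for nonlocal minimal surfaces no hypothesis of this kind is needed.

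\subsection{Nonlocal minimal surfaces}
Fix $n\ge2$ and $s\in(0,1)$, and write $K(z)=|z|^{-n-s}$. The fractional perimeter of Caffarelli, Roquejoffre and Savin~\cite{CRS10} and its first variation are
\begin{align*}
\Per_s(E;\Omega)&=\frac12\iint_{\R^{2n}\setminus(\Omega^c)^2}|\chi_E(x)-\chi_E(y)|\,K(x-y)\dd x\dd y,\\
\mathrm H_{s,E}(x)&=\PV\int_{\R^n}\big(1-2\chi_E(y)\big)K(y-x)\dd y .
\end{align*}
Interiors, closures and boundaries of measurable sets are meant in the measure theoretic sense.

\begin{defn} \label{def:min}
A set $E\subset\R^n$ is \emph{$s$-minimal in an open set $\Omega$} if $|\partial E|=0$ and, at every $x\in\partial E\cap\Omega$,
\begin{itemize}[leftmargin=18pt]
\item $\mathrm H_{s,E}(x)\le0$ whenever $E$ has an exterior tangent ball at $x$;
\item $\mathrm H_{s,E}(x)\ge0$ whenever $E$ has an interior tangent ball at $x$.
\end{itemize}
We identify $E$ with its interior, and we omit $\Omega$ when $\Omega=\R^n$.
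\end{defn}

This is the usual viscosity notion, and it covers smooth solutions as well as minimisers. The condition $|\partial E|=0$ discards sets, such as those with $\partial E=\R^n$, for which the inequalities are vacuous.

An \emph{$s$-minimal cone} is a dilation invariant $s$-minimal set $\cC\ne\varnothing,\R^n$. It is \emph{regular} if $\partial\cC\setminus\{0\}$ is smooth. A set $F$ is \emph{inward minimising in a ball $B$} if $\Per_s(F;B)\le\Per_s(G;B)$ for all $G\subset F$ with $F\setminus G\subset B$. It is \emph{inward minimising} if this holds in every ball.

Cozzi and Thompson~\cite{CT26} proved that, in every dimension, a smooth $s$-minimal set contained in a half-space is a half-space. They also treated viscosity solutions that satisfy density estimates, and such estimates were then obtained in general by Kwa\'snicki and Thompson~\cite{KT26}. Meanwhile, singular minimising cones have been found. The Simons cone in $\R^8$ is minimising for every $s$~\cite{dPW26}, and a Lawson cone from~\cite{DDW18} is minimising in $\R^7$ for small $s$~\cite{P26,GQWZ26}. For the latter, smooth minimising foliations of the two sides are constructed in~\cite{GQWZ26}.

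\subsection{The half-space theorem for cones}
Our main result describes all the nonlocal minimal surfaces contained in a regular cone.

\begin{thm} \label{thm:main}
Let $n\ge2$, $s\in(0,1)$, and let $\cC\subset\R^n$ be a regular $s$-minimal cone.
\begin{enumerate}[label=$(\roman*)$,leftmargin=25pt]
\item There is a non-empty $s$-minimal set $S$ with $\overline S\subset\cC$ if and only if $\cC$ is inward minimising.
\item In that case, every non-empty $s$-minimal set $E$ with $\overline E\subset\cC$ equals $\lambda S$ for some $\lambda>0$. The boundary of $S$ is smooth and meets each ray of $\cC$ exactly once, and $S$ minimises $\Per_s$ in every ball compactly contained in $\cC$.
\end{enumerate}
\end{thm}

Since $\R^n\setminus\cC$ is connected, the hypothesis $\overline E\subset\cC$ just says that $\partial E\subset\cC$, up to replacing $E$ by its complement. If $\cC$ is a half-space, one may take a translate of $\cC$ as $S$, and Theorem~\ref{thm:main} becomes the theorem of~\cite{CT26}.

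For singular cones the theorem turns a purely set theoretic assumption into regularity, minimality and symmetry. For example, every nonlocal minimal surface on one side of the Simons cone in $\R^8$ is smooth and $O(4)\times O(4)$-invariant. In the other direction, an inward minimising cone is stable. Hence a non-flat regular cone contains no nonlocal minimal surface if $n=3$, by~\cite{T26}, or if $3\le n\le7$ and $s$ is close to $1$, by~\cite{DSTV26}.

The obstruction in part $(i)$ persists for cones with arbitrary singularities.

\begin{thm} \label{thm:any}
Let $\cC$ be any $s$-minimal cone of locally finite $s$-perimeter. If some non-empty $s$-minimal set $E$ satisfies $\overline E\subset\cC$, then $\cC$ is inward minimising, and $|(\cC\setminus E)\cap B_R|=O(R^{n-1})$ as $R\to\infty$.
\end{thm}

Theorem~\ref{thm:main} also has a local form. It is an analogue of the smoothing theorem in~\cite{HS85} and of the one-sided curvature estimate of Colding and Minicozzi~\cite{CM04}. The first of these requires minimality and the second requires that the surface be a disc. Neither is required here.

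\begin{thm} \label{thm:local}
Let $F$ be $s$-minimal in $B_1$, with $0\in\partial F$. Assume that every sequence $r_j\to0^+$ has a subsequence along which $F/r_j$ converges in $L^1_{\rm loc}$ to a regular $s$-minimal cone. Then there are $\eps,M>0$, depending only on $F$, with the following property. If $E$ is $s$-minimal in $B_1$ and $\overline E\cap B_1\subset F$, then $\partial E\cap B_\eps$ is smooth, and its second fundamental form at $x$ is bounded by $M/|x|$.
\end{thm}

We do not prove uniqueness for cones with non-isolated singularities. Nor do we decide whether singular minimising cones exist in dimensions four to six.

\subsection{Strategy of the proof}
The argument of~\cite{CT26} uses explicit barriers over a hyperplane. Over a general cone none is available, and we compare $E$ with its own dilates.

The basic tool is Proposition~\ref{prop:harnack}. It bounds the distance between two disjoint, nested viscosity solutions from below by a weighted volume of the region between them. It is used at singular points, with no control on the perimeter. Its proof adapts the rotation device behind Caffarelli's sup-convolutions of variable radius~\cite{C87}. Harnack inequalities for minimisers appear in~\cite{CC19,DSV25}.

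Applied to $E$ and $\cC$, this bound shows that $\partial E$ is a graph over $\partial\cC$ near infinity, with an almost decreasing height. It follows that $\lambda E\subset E$ for large $\lambda$. A telescoping sum over the dilates $\lambda^jE$ then shows that the gap between $\lambda E$ and $E$ is a definite fraction of the gap between $E$ and $\cC$, at all large scales. This lets us decrease $\lambda$ to $1$. So $E$ is quantitatively star-shaped, and therefore Lipschitz, locally minimising and smooth. Uniqueness follows from a comparison principle at infinity.

\section{Auxiliary results}

The letters $c,C$ denote positive constants. In this section they depend only on $n$ and $s$, unless stated otherwise.

\subsection{Viscosity solutions and their limits}
We have no perimeter bounds, so a limit of $s$-minimal sets is not a priori a set. We therefore work with \emph{triples} $\cE=(O,f,A)$, where $O$ is open, $A\supset O$ is closed, and $\chi_O\le f\le\chi_A$ almost everywhere. A set $E$ is identified with $(\operatorname{int}E,\chi_E,\overline E)$. Put
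$$
\mathrm H[f](x)=\PV\int_{\R^n}\big(1-2f(y)\big)K(y-x)\dd y .
$$
If an open ball $B$ is disjoint from $A$ and $x\in\partial B$, then
\begin{equation} \label{PV}
\mathrm H[f](x)=\mathrm H_{s,B^c}(x)+2\int_{B^c}\big(1-f(y)\big)K(y-x)\dd y\in(-\infty,+\infty].
\end{equation}
We call $\cE$ a \emph{subsolution} in $\Omega$ if $\mathrm H[f](x)\le0$ whenever, in addition, $x\in A\cap\Omega$. We call it a \emph{supersolution} if $(A^c,1-f,O^c)$ is a subsolution.

The next lemma is a special case of the estimates in~\cite{KT26}. We include a short proof.

\begin{lem} \label{lem:density}
If $E$ is $s$-minimal in $B_r(x)$ and $x\notin E$, then $|B_r(x)\setminus E|\ge cr^n$.
\end{lem}

\begin{proof}
Let $x=0$ and $r=1$. For $y\in E\cap B_{1/4}$ set $\rho=\dist(y,\partial E)\le1/4$, and let $q\in\partial E$ be a nearest point. A supersolution with an interior ball of radius $\rho$ at $q$ satisfies $|B_\rho(q)\setminus E|\ge c\rho^n$, by~\cite[Proposition~2.10]{CT26}. Hence $|B_{2\rho}(y)\setminus E|\ge c\rho^n$, and $B_{2\rho}(y)\subset B_1$. Vitali's covering lemma gives $|E\cap B_{1/4}|\le C|B_1\setminus E|$. As $|\partial E|=0$, we get $|B_{1/4}|\le(C+1)|B_1\setminus E|$.
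\end{proof}

We use the known regularity of flat solutions. The $C^{1,\alpha}$ estimate is~\cite[Theorem~6.1]{CRS10}, proved for viscosity solutions in~\cite[Theorem~1.10]{M25}. The higher estimates follow from the bootstrap argument of~\cite{BFV14}, which uses only the equation.

\begin{prop} \label{prop:flat}
There are $\eps_0,\sigma_0>0$ such that, if $E$ is $s$-minimal in $B_1$ and
$$
\{x_n<-\eps_0\}\cap B_1\subset E\cap B_1\subset\{x_n<\eps_0\},
$$
then $E$ coincides in $B_{\sigma_0}$ with the subgraph of a smooth function whose $C^3$ norm is at most $C$.
\end{prop}

Let $E_j$ be $s$-minimal in $B_{R_j}$, with $R_j\to\infty$. Along a subsequence, $\overline{E_j}\to A$ and $E_j^c\to O^c$ in the sense of Kuratowski, and $\chi_{E_j}\to f$ weakly-$*$ in $L^\infty$. We then write $E_j\to\cE=(O,f,A)$. Let $\cS$ be the class of all such limits. It contains the entire $s$-minimal sets and is invariant under similarities.

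\begin{lem} \label{lem:limits}
Let $E_j\to\cE\in\cS$.
\begin{enumerate}[label=$(\alph*)$,leftmargin=25pt]
\item $\cE$ is a subsolution and a supersolution in $\R^n$.
\item For all $r>0$, we have $\int_{B_r(x)}(1-f)\ge cr^n$ if $x\notin O$, and $\int_{B_r(x)}f\ge cr^n$ if $x\in A$.
\item If $\overline{B_1}\cap\{x_n\le-\eps_0/2\}\subset O$ and $A\cap\overline{B_1}\subset\{x_n<\eps_0/2\}$, then the conclusion of Proposition~\ref{prop:flat} holds for $E_j$ with $j$ large, and for $\cE$.
\end{enumerate}
\end{lem}

\begin{proof}
Parts $(b)$ and $(c)$ follow from Lemma~\ref{lem:density} and Proposition~\ref{prop:flat} by passing to the limit. For $(a)$, let $B=B_r(z)$ be disjoint from $A$, with $x\in A\cap\partial B$. After shrinking $B$ we may assume that $\overline B\cap A=\{x\}$. The largest balls centred at $z$ and disjoint from $\overline{E_j}$ have radii tending to $r$, and they touch $\overline{E_j}$ at points $x_j\to x$. The right-hand side of~\eqref{PV} is lower semicontinuous along this sequence, as one sees by truncating $K$. Hence $\mathrm H[f](x)\le0$. The other inequality is symmetric.
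\end{proof}

\subsection{A Harnack inequality for the distance}
For bounded $\phi$ and $R>0$, define
$$
\cM_R(\phi)=R^{1+s}\int_{\R^n}\frac{\phi(y)}{(R+|y|)^{n+s}}\dd y ,
$$
and write $\cM_R(D)=\cM_R(\chi_D)$ for sets. With $\phi_\lambda(y)=\phi(y/\lambda)$, we have for $\phi\ge0$ and $\lambda\ge1$
\begin{equation} \label{scaling}
\cM_R(\phi_\lambda)=\lambda\,\cM_{R/\lambda}(\phi),\qquad
\lambda^{-s}\cM_R(\phi)\le\cM_R(\phi_\lambda)\le\lambda^n\cM_R(\phi).
\end{equation}
In particular, $\cM_R(\phi)$ and $\cM_{R'}(\phi)$ are comparable when $R$ and $R'$ are.

\begin{prop} \label{prop:harnack}
Let $\cE_1$ be a subsolution and $\cE_2$ a supersolution in $B_{3R}$, with $A_1\cap\overline{B_{3R}}\subset O_2$. Then, for every $x\in A_1\cap\overline{B_R}$,
$$
\cM_R\big((f_2-f_1)_+\big)\le C\dist(x,O_2^c)+C\,\cM_R\big((f_1-f_2)_+\big).
$$
\end{prop}

\begin{proof}
Let $R=1$ and $\eta(y)=(4-|y|^2)_+^2$. Then $|\nabla\eta|\le8\sqrt\eta$ and $|D^2\eta|\le C$. Set
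$$
\eps=\inf_{y\in A_1\cap B_2}\frac{\dist(y,O_2^c)}{\eta(y)}\le\dist(x,O_2^c).
$$
The left-hand side of the desired inequality is bounded, so we may assume that $\eps$ is small. The numerator is bounded below on $A_1\cap\overline{B_2}$. Thus $\eps>0$, and the infimum is attained at some $x_0\in B_2$. Put $\eta_0=\eta(x_0)$, and choose a unit vector $e$ with $y_0=x_0+\eps\eta_0e\in O_2^c$.

The ball $B_{\eps\eta_0}(x_0)$ lies in $O_2$ and has $y_0$ on its boundary. The open set $\{y:|y-y_0|<\eps\eta(y)\}$ is disjoint from $A_1$, and its boundary is smooth near $x_0$ and contains $x_0$. Hence
\begin{equation} \label{twoineq}
\mathrm H[f_1](x_0)\le0\le\mathrm H[f_2](y_0),
\end{equation}
and both quantities are finite by~\eqref{PV}.

We now move $x_0$ to $y_0$ by a map that is conformal at $x_0$. Let $L=I+\eps P$ be a multiple $\kappa>0$ of a rotation, chosen so that $L^Te=e+\eps\nabla\eta(x_0)$ and $|P|\le C|\nabla\eta(x_0)|\le C\sqrt{\eta_0}$. For a small constant $\theta$, set $\rho=\theta\sqrt{\eta_0}$ and
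$$
V(x_0+z)=\Big(1-\frac{|z|^2}{\rho^2}\Big)_+^3\,(\eta_0e+Pz).
$$
For $|z|\le\rho$ we have $x_0+z\in B_2$ and $\eta(x_0+z)\ge\eta_0/2$. Since $P^Te=\nabla\eta(x_0)$, we also have
$$
|\eta_0e+Pz|\le\eta_0+\nabla\eta(x_0)\cdot z+\frac{|Pz|^2}{2\eta_0}\le\eta(x_0+z)+C|z|^2 .
$$
Therefore $|V(x_0+z)|\le\eta(x_0+z)+\big(C-\frac1{2\theta^2}\big)|z|^2$. We fix $\theta$ so that $|V|<\eta$ in $B_2\setminus\{x_0\}$. Then $\|V\|_{C^2}\le C$.

The map $T=\mathrm{id}+\eps V$ is a diffeomorphism, equal to the identity outside $B_2$. It satisfies $T(x_0)=y_0$ and $DT(x_0)=L$. By the definition of $\eps$, it sends $(A_1\cap B_3)\setminus\{x_0\}$ into $O_2$. Thus $\tilde f=f_1\circ T^{-1}\le f_2$ in $B_3$. Because $L$ is conformal and $\|D^2T\|_\infty\le C\eps$,
$$
\det DT(x_0+z)\,K\big(T(x_0+z)-y_0\big)=\kappa^{-s}K(z)\big(1+O(\eps\min\{|z|,1\})\big).
$$
The function $\min\{|z|,1\}K(z)$ is integrable, as $s<1$. Moreover, $T^{-1}(B_r(y_0))$ and $B_{r/\kappa}(x_0)$ differ within a shell of width $O(r^2)$, which does not affect the principal value. Changing variables, we obtain
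$$
\mathrm H[\tilde f](y_0)\le\kappa^{-s}\mathrm H[f_1](x_0)+C\eps\le C\eps .
$$
Together with~\eqref{twoineq}, this gives
$$
\int_{\R^n}(f_2-\tilde f)(y)\,K(y-y_0)\dd y\le C\eps .
$$
In $B_3$ we have $f_2-\tilde f\ge0$ and $K(\cdot-y_0)\ge c$, and $\int_{B_3}\tilde f\le\int_{B_3}f_1+C\eps$. Outside $B_3$ we have $\tilde f=f_1$, and $K(y-y_0)$ is comparable to $(1+|y|)^{-n-s}$. The claim follows.
\end{proof}

\subsection{Sliding and minimality}
That a foliation by solutions forces minimality is known in the smooth setting; see~\cite{C20}. Proposition~\ref{prop:harnack} gives a version without regularity.

\begin{lem} \label{lem:slide}
Let $E$ and $F$ be $s$-minimal. Suppose that $F$ has locally finite $s$-perimeter and unbounded boundary. Let $B$ be a ball and $I\subset(0,\infty)$ an interval such that
\begin{itemize}[leftmargin=18pt]
\item $\lambda\overline E\subset F$ for all $\lambda\in I$;
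\item $\lambda\overline E\cap\overline B=\varnothing$ for some $\lambda\in I$;
\item $\inf_{\lambda\in I}|(F\setminus\lambda E)\cap B|=0$.
\end{itemize}
Then $F$ is inward minimising in $B$.
\end{lem}

\begin{proof}
Let $G$ minimise $\Per_s(\cdot\,;B)$ among the subsets of $F$ that agree with $F$ outside $B$. Then $G$ is a supersolution in $\R^n$. Indeed, near a point of $F$ every outward perturbation of $G$ is admissible, so~\cite[Theorem~5.1]{CRS10} applies. At a point of $\partial F$ where $G$ has an interior tangent ball, $\mathrm H_{s,G}\ge\mathrm H_{s,F}\ge0$.

Let $J=\{\lambda\in I:\lambda\overline E\subset\operatorname{int}G\}$. This condition can only fail in the compact set $\overline B$, so $J$ is non-empty and relatively open. Let $\lambda_k\in J$ tend to $\lambda\in I$. Near a point of $\partial F\setminus\overline B$ we find a closed ball in $F\setminus(\overline B\cup\lambda\overline E)$. This ball lies in $G\setminus\lambda_kE$ for large $k$. By Proposition~\ref{prop:harnack}, for each $R$ the distance from $\lambda_k\overline E\cap B_R$ to $\overline{G^c}$ is bounded below independently of $k$. Hence $\lambda\in J$. We conclude that $J=I$, and the third assumption gives $G=F$.
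\end{proof}

\subsection{An upper bound in the smooth region}
We write $x=(x',x_n)$, denote by $B'_r$ the balls of $\R^d$, and set $d=n-1$. We recall the Harnack and H\"older estimates for measurable kernels~\cite{DKP14,C17}. Let $a(x',y')$ be symmetric and comparable to $|x'-y'|^{-d-1-s}$. Let $w\ge0$ be a bounded weak solution of
$$
\PV\int_{\R^d}\big(w(x')-w(y')\big)a(x',y')\dd y'=h\quad\text{in }B'_{2r}(z').
$$
Then, for some $\alpha\in(0,1)$ and $C$ depending also on the comparability constant,
\begin{equation} \label{DGNM}
\sup_{B'_r(z')}w+r^\alpha[w]_{C^\alpha(B'_r(z'))}\le C\Big(r^{-d}\|w\|_{L^1(\R^d)}+r^{1+s}\|h\|_{L^\infty(B'_{2r}(z'))}\Big).
\end{equation}

\begin{lem} \label{lem:upper}
Let $\cE_1,\cE_2\in\cS$, with $f_1\le f_2$. Suppose that in $B'_1\times(-1,1)$ they are the subgraphs of functions $u_1,u_2$ with $|u_i|\le1/2$ and $\|u_i\|_{C^2}\le M$. Then
$$
\|u_2-u_1\|_{C^\alpha(B'_{1/16})}\le C\,\cM_1(f_2-f_1),
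$$
where $\alpha$ and $C$ depend only on $n$, $s$ and $M$.
\end{lem}

\begin{proof}
Take $\zeta\in C_c^\infty(B_1';[0,1])$ with $\zeta=1$ on $B'_{1/2}$. Let $U_i$ be the entire subgraph of $\zeta u_i$. Put $w=\zeta(u_2-u_1)\ge0$ and $\mu=\cM_1(f_2-f_1)$. Then $|U_2\setminus U_1|=\|w\|_{L^1}\le C\mu$.

For $x'\in B'_{1/4}$ and $x_i=(x',u_i(x'))$, the equation reads
$$
\mathrm H_{s,U_i}(x_i)=2\int_{\R^n}(f_i-\chi_{U_i})(y)\,K(y-x_i)\dd y .
$$
The integrand vanishes in $B'_{1/2}\times(-1,1)$. Hence the right-hand sides for $i=1$ and $i=2$ differ by at most $C(\mu+w(x'))$. With $\Gamma(t)=\int_0^t(1+\tau^2)^{-(n+s)/2}\dd\tau$, the left-hand side is
$$
2\,\PV\int_{\R^d}\Gamma\Big(\frac{\zeta u_i(x')-\zeta u_i(y')}{|x'-y'|}\Big)\frac{\dd y'}{|x'-y'|^{d+s}};
$$
see~\cite{BFV14}. The function $\Gamma'$ is even and positive. Subtracting the two equations, we see that $w$ solves a linear equation of the above type in $B'_{1/4}$, with $|h|\le C(\mu+w)$. The principal values converge uniformly, so the equation also holds weakly.

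Let $\delta(x')=1/4-|x'|$, and let $z'\in B'_{1/4}$ maximise $\delta^dw$. Apply~\eqref{DGNM} with $r=\theta\delta(z')$ and $\theta\le1/4$. Since $w\le2^dw(z')$ in $B'_{2r}(z')$, we get
$$
w(z')\le Cr^{-d}\mu+C\theta^{1+s}w(z').
$$
For small $\theta$ this yields $\delta^dw\le C\mu$. So $|h|\le C\mu$ in $B'_{1/8}$, and a second application of~\eqref{DGNM} finishes the proof.
\end{proof}

\section{Proof of Theorem~\ref{thm:any}}

Fix $x_*\in\overline E$. Proposition~\ref{prop:harnack}, applied to $E$ and $\cC$, gives $\cM_R(\cC\setminus E)\le C\dist(x_*,\cC^c)$ for all $R\ge|x_*|$. Hence $|(\cC\setminus E)\cap B_R|\le CR^{n-1}$ for these $R$. In particular, $\lambda E\to\cC$ in $L^1_{\rm loc}$ as $\lambda\to0^+$. Since $0\notin\overline E$, the set $\lambda\overline E$ misses any given closed ball when $\lambda$ is large. Lemma~\ref{lem:slide}, with $F=\cC$ and $I=(0,\infty)$, shows that $\cC$ is inward minimising. \qed

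\section{Proof of Theorem~\ref{thm:main}$(ii)$}

From now on $\cC$ is a regular $s$-minimal cone. Let $\cS_\cC$ be the class of $\cE\in\cS$ with $\varnothing\ne A\subset\cC$. We prove the following stronger statement, which is also needed in Section~\ref{sec:last}.

\begin{thm} \label{thm:tech}
Every element of $\cS_\cC$ is an $s$-minimal set $S$ with smooth boundary. This boundary meets each ray of $\cC$ exactly once, and $S$ minimises $\Per_s$ in every ball compactly contained in $\cC$. Any two elements of $\cS_\cC$ are dilates of each other.
\end{thm}

\begin{proof}
Let $\Sigma=\partial\cC\setminus\{0\}$, with inner unit normal $\nu$, and let $D(x)=\dist(x,\cC^c)$. For $\cE\in\cS_\cC$ put
$$
m(R)=\cM_R(\chi_\cC-f),\qquad a=\dist(0,A).
$$
Both are positive, since $0\notin A$.

\medskip\noindent
\textbf{Step 1. The behaviour at infinity.}
Proposition~\ref{prop:harnack}, applied to $\cE$ and $\cC$, gives
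\begin{equation} \label{lower}
m(R)\le C\,D(x)\qquad\text{for all }x\in A\cap\overline{B_R}.
\end{equation}
In particular $m$ is bounded on $[a,\infty)$. For $x\in\cC\setminus O$ with $|x|\ge a$, Lemma~\ref{lem:limits}$(b)$ with $r=D(x)\le|x|$ yields
$$
D(x)^n\le C\int_{B_{2|x|}}(\chi_\cC-f)\le C|x|^{n-1}m(2|x|).
$$
So $D(x)=o(|x|)$ on $\cC\setminus O$. We can therefore apply Lemma~\ref{lem:limits}$(c)$ in the balls $B_{\delta|p|}(p)$, for $p\in\Sigma$ far from the origin and a small $\delta$ depending only on $\cC$. It follows that, outside a large ball,
$$
\cC\setminus O=\{p+t\nu(p):0<t\le v(p)\},\qquad
\cC\setminus A=\{p+t\nu(p):0<t<v(p)\},
$$
for a smooth $v>0$ with $|p|^{-1}v+|\nabla v|+|p||\nabla^2v|\to0$. The dilate $\lambda\cE=(\lambda O,f_\lambda,\lambda A)$ has graph function $\lambda v(p/\lambda)$. For $\cC$ itself we set $v=0$.

Let $\cE_1\in\cS_\cC$ and $\cE_2\in\cS_\cC\cup\{\cC\}$, with $f_1\le f_2$. For large $|p|$ we have
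\begin{align}
v_1(p)-v_2(p)&\le C\,\cM_{|p|}(f_2-f_1), \label{gapup}\\
v_1(p)-v_2(p)&\ge c\,\cM_{|p|}(f_2-f_1)\qquad\text{if }A_1\subset O_2 . \label{gaplow}
\end{align}
Here $c$ and $C$ depend only on $\cC$. The first bound is Lemma~\ref{lem:upper}, rescaled to a cylinder around $p$ of size comparable to $|p|$. The second is Proposition~\ref{prop:harnack}.

Take $\cE_2=\cC$ in Lemma~\ref{lem:upper}. In such a cylinder, $v$ is obtained from the difference of the Cartesian graph functions by a bi-Lipschitz change of variables and multiplication by a Lipschitz factor, with scale invariant bounds. So, for large $|p|$ and $\lambda$ close to $1$, we also have
\begin{equation} \label{holder}
|\lambda v(p/\lambda)-v(p)|\le C|\lambda-1|^\alpha\,m(|p|).
\end{equation}
By~\eqref{gapup},
\begin{equation} \label{upper}
D(x)\le C\,m(|x|)\qquad\text{for }x\in\cC\setminus O\text{ with }|x|\text{ large}.
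\end{equation}
Now apply~\eqref{lower} with $R\ge2r$, at a point of the graph lying over $|p|=r$. Combining the result with~\eqref{gapup} and~\eqref{scaling}, we find $C_1\ge1$, depending on $\cE$, such that
\begin{equation} \label{mono}
m(R)\le C_1\,m(r)\qquad\text{for all }R\ge r\ge a .
\end{equation}

Finally, we record an openness property. Let $\cE_1,\cE_2\in\cS_\cC$, let $m_1$ be the function $m$ of $\cE_1$, and let $c_0>0$. Then
\begin{equation} \label{open}
\begin{gathered}
\text{if }\dist(x,O_2^c)\ge c_0\,m_1(|x|)\text{ for all }x\in A_1,\\
\text{then }\lambda A_1\subset O_2\text{ for all }\lambda\text{ close to }1.
\end{gathered}
\end{equation}
Outside a fixed large ball this follows from~\eqref{holder}. Inside that ball it follows by compactness.

\medskip\noindent
\textbf{Step 2. Every solution is star-shaped.}
In this step the constants may depend on $\cE$. If $x\in\lambda A$ and $\lambda\ge1$, then $|x|\ge\lambda a$. By~\eqref{lower} and~\eqref{mono},
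$$
D(x)=\lambda D(x/\lambda)\ge c\lambda\,m(|x|/\lambda)\ge c\lambda\,m(|x|).
$$
Comparing with~\eqref{upper}, we find $\Lambda\ge2$ such that $\lambda A\subset O$ for all $\lambda\ge\Lambda/2$.

Suppose that $\lambda\in(1,\Lambda]$ and $\lambda A\subset O$. Let $N$ be the least integer with $\lambda^N\ge2C_1$. Then $N\le C/(\lambda-1)$ and $\lambda^N\le2C_1\Lambda$. For $R\ge R_1=2C_1\Lambda a$, estimates~\eqref{mono} and~\eqref{scaling} give
\begin{align*}
m(R)&\le\lambda^Nm(R/\lambda^N)-m(R)=\cM_R\big(f-f_{\lambda^N}\big)\\
&=\sum_{j=0}^{N-1}\cM_R\big((f-f_\lambda)_{\lambda^j}\big)\le N\lambda^{nN}\cM_R(f-f_\lambda).
\end{align*}
Hence
\begin{equation} \label{telescope}
\cM_R(f-f_\lambda)\ge c\,(\lambda-1)\,m(R)\qquad\text{for }R\ge R_1 .
\end{equation}
Proposition~\ref{prop:harnack} then yields
\begin{equation} \label{star}
\dist(x,O^c)\ge c\,(\lambda-1)\,m(R)\qquad\text{for }x\in\lambda A\cap\overline{B_R},\ R\ge R_1 .
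\end{equation}

Let $\lambda_*$ be the infimum of the $\lambda>1$ such that $tA\subset O$ for all $t\ge\lambda$, and suppose that $\lambda_*>1$. Letting $\lambda\downarrow\lambda_*$ in~\eqref{star} and using~\eqref{scaling}, we see that the hypothesis of~\eqref{open} holds for $\cE_1=\lambda_*\cE$ and $\cE_2=\cE$. So $\lambda A\subset O$ for all $\lambda$ near $\lambda_*$, against the definition of $\lambda_*$. Thus $\lambda A\subset O$ for every $\lambda>1$. In particular, \eqref{telescope} and~\eqref{star} hold for all $\lambda\in(1,\Lambda]$.

\medskip\noindent
\textbf{Step 3. Regularity and minimality.}
By Step~2, the set $A\setminus O$ meets each ray at most once, so it has measure zero. Also, $A$ is the closure of $O$. With Lemma~\ref{lem:limits}, this shows that $\cE$ is the triple of the $s$-minimal set $S=O$. Each ray of $\cC$ starts outside $A$ and, by Step~1, ends in $S$. Hence it meets $\partial S$ exactly once.

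By~\eqref{star}, for $x\in\overline S$ in a bounded region and $\lambda\in(1,2]$, the set $S$ contains a ball centred at $\lambda x$ of radius $c(\lambda-1)$. So near each point of $\partial S$, all points of $\overline S$ are vertices of translates of one fixed truncated open cone contained in $S$. Therefore $\partial S$ is locally a Lipschitz graph.

Let $B$ be a ball with $\overline B\subset\cC$. Lemma~\ref{lem:slide}, with $E=F=S$ and $I=(1,\infty)$, shows that $S$ is inward minimising in $B$. By Step~1, $\overline B\subset\lambda S$ for small $\lambda$. So the same lemma, with $E=F=\R^n\setminus\overline S$ and $I=(0,1)$, shows that the complement of $S$ is inward minimising in $B$. For any competitor $G$ in $B$, submodularity gives
$$
\Per_s(G;B)+\Per_s(S;B)\ge\Per_s(G\cap S;B)+\Per_s(G\cup S;B)\ge2\Per_s(S;B).
$$
Thus $S$ is a minimiser in $B$. A minimiser with Lipschitz boundary is smooth, by Figalli and Valdinoci~\cite[Theorem~1.1]{FV17}.

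\medskip\noindent
\textbf{Step 4. A comparison principle at infinity.}
We claim that there is $\theta>0$, depending only on $\cC$, with the following property. Let $S,S'\in\cS_\cC$ and $W\in\cS_\cC\cup\{\cC\}$, with $S\cup S'\subset W$, and let $\lambda>1$. If
\begin{equation} \label{hyp}
\cM_R(W\setminus S)\le\theta\,\cM_R(W\setminus\lambda S')
\end{equation}
along a sequence $R\to\infty$, then $\lambda S'\subset S$.

Fix a large $R$ in the sequence and put $\mu=\cM_R(W\setminus\lambda S')>0$. Note that $\lambda\overline{S'}\subset W$. For $R\le|p|\le8R$, bounds~\eqref{gaplow} and~\eqref{gapup} give
$$
v_{\lambda S'}(p)-v_W(p)\ge c\mu,\qquad v_S(p)-v_W(p)\le C\theta\mu .
$$
If $\theta$ is small, then in the annulus $Z=\overline{B_{4R}}\setminus B_{2R}$ we have
\begin{equation} \label{annulus}
\lambda\overline{S'}\cap Z\subset S,\qquad|(S\setminus\lambda S')\cap Z|\ge c\mu R^{n-1}.
\end{equation}

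Suppose that $\lambda\overline{S'}\cap\overline{B_{4R}}\not\subset S$. Let $t\ge\lambda$ be the largest number with $t\overline{S'}\cap\overline{B_{4R}}\not\subset S$. Then $tS'\cap B_{4R}\subset S$. By~\eqref{annulus} and $tS'\subset\lambda S'$, the smooth boundaries of $tS'$ and $S$ meet at a point $x\in B_{2R}$. Outside $B_{4R}$ we have $\chi_S-\chi_{tS'}\ge-\chi_{W\setminus S}$. Using~\eqref{annulus} and~\eqref{hyp}, we get
$$
0=\mathrm H_{s,tS'}(x)-\mathrm H_{s,S}(x)=2\int_{\R^n}(\chi_S-\chi_{tS'})(y)\,K(y-x)\dd y\ge(c-C\theta)\,\mu R^{-1-s}.
$$
This is impossible for small $\theta$. Hence $\lambda S'\cap B_{4R}\subset S$, and letting $R\to\infty$ proves the claim.

\medskip\noindent
\textbf{Step 5. Conclusion.}
Let $S,S'\in\cS_\cC$. After exchanging them if necessary, $m_S(R)\le m_{S'}(R)$ along a sequence $R\to\infty$. By~\eqref{mono}, for $\lambda\ge1$ and large $R$,
$$
\cM_R(\cC\setminus\lambda S')=\lambda\,m_{S'}(R/\lambda)\ge\frac\lambda{C_1}\,m_{S'}(R).
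$$
So Step~4, with $W=\cC$, gives $\lambda S'\subset S$ for large $\lambda$. The sets $\lambda S'$ exhaust $\cC$ as $\lambda\to0^+$, and $S\neq\cC$. Hence there is a least $\lambda_0>0$ with $S_1:=\lambda_0S'\subset S$.

Suppose that $S_1\ne S$. Two distinct nested smooth solutions cannot touch, since their nonlocal mean curvatures would differ at the contact point. Thus $\overline{S_1}\subset S$. If $\cM_R(S\setminus S_1)\ge c_0\,m_{S_1}(R)$ held for some $c_0>0$ and all large $R$, then Proposition~\ref{prop:harnack} and~\eqref{open} would allow us to decrease $\lambda_0$. Since $m_{S_1}(R)=m_S(R)+\cM_R(S\setminus S_1)$, it follows that
$$
\cM_R(S\setminus S_1)=o\big(m_S(R)\big)\qquad\text{along a sequence }R\to\infty .
$$
On the other hand, for $\lambda\in(1,2]$, estimate~\eqref{telescope} gives $\cM_R(S\setminus\lambda S)\ge c(\lambda-1)m_S(R)$ for large $R$. We may therefore apply Step~4 with $(S_1,S,S)$ in place of $(S,S',W)$. It shows that $\lambda S\subset S_1$ for every $\lambda\in(1,2]$. So $S\subset S_1$, a contradiction. Hence $S=\lambda_0S'$.
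\end{proof}

\section{Proofs of Theorem~\ref{thm:main}$(i)$ and Theorem~\ref{thm:local}} \label{sec:last}

Both proofs use the following alternative.

\begin{lem} \label{lem:alt}
Let $E_j$ and $F_j$ be $s$-minimal in $B_{R_j}$, with $R_j\to\infty$ and $\overline{E_j}\cap B_{R_j}\subset F_j$. Suppose that $F_j$ converges in $L^1_{\rm loc}$ to a regular $s$-minimal cone $\cC$, and that $E_j\to\cE$ with $A\ne\varnothing$. Then either $\cE=\cC$ or $\cE\in\cS_\cC$.
\end{lem}

\begin{proof}
Clearly $f\le\chi_\cC$. Let $x\in A$, take $x_j\in\overline{E_j}$ with $x_j\to x$, and fix $R>|x|$. We have $\cM_R(E_j\setminus F_j)\to0$ and $\limsup_j\dist(x_j,F_j^c)\le\dist(x,\cC^c)$. Passing to the limit in Proposition~\ref{prop:harnack} gives
$$
\cM_R(\chi_\cC-f)\le C\dist(x,\cC^c).
$$
So either $A\subset\cC$ or $f=\chi_\cC$. In the second case, Lemma~\ref{lem:limits}$(b)$ shows that $O=\cC$ and $A=\overline\cC$.
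\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}$(i)$]
Necessity is Theorem~\ref{thm:any}. For sufficiency we follow the scheme of~\cite{HS85}. Suppose that $\cC$ is inward minimising. Put $\cC_\rho=\{x:\dist(x,\cC^c)>\rho\}$. Let $G_\rho$ minimise $\Per_s(\cdot\,;B_1)$ among the subsets of $\cC_\rho$ that agree with $\cC_\rho$ outside $B_1$.

We check that $G_\rho$ is $s$-minimal in $B_1$. By~\cite[Theorem~5.1]{CRS10}, it is a subsolution in $B_1$ and a supersolution in $B_1\cap\cC_\rho$. Suppose that it has an interior tangent ball at $x\in\partial\cC_\rho$, and choose $y\in\partial\cC$ with $|y-x|=\rho$. Then $G_\rho+y-x\subset\cC$, whence $\mathrm H_{s,G_\rho}(x)\ge\mathrm H_{s,\cC}(y)\ge0$. Finally $|\partial G_\rho|=0$, because $G_\rho$ is a local minimiser in $B_1\cap\cC_\rho$ and $|\partial\cC_\rho|=0$.

Since $\cC$ is regular, the sets $\cC_\rho$ have uniformly bounded classical perimeter in $B_2$. They converge to $\cC$ in $L^1_{\rm loc}$ as $\rho\to0^+$, so $\Per_s(\cC_\rho;B_1)\to\Per_s(\cC;B_1)$. Along a subsequence, $G_\rho$ converges in $L^1_{\rm loc}$ to a set $G\subset\cC$ that agrees with $\cC$ outside $B_1$ and has $\Per_s(G;B_1)\le\Per_s(\cC;B_1)$. As $\cC$ is inward minimising in $B_2$, so is $G$. At a point $x\in\partial\cC$ with $1<|x|<2$ we then have
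$$
0\ge\mathrm H_{s,G}(x)=2\int_{\cC\setminus G}K(y-x)\dd y .
$$
Hence $G=\cC$.

Consequently $d_\rho=\dist(0,G_\rho)\ge\rho$ tends to $0$. Along a further subsequence, $G_\rho/d_\rho\to\cE\in\cS$, with $\dist(0,A)=1$. In particular $\cE\ne\cC$. Lemma~\ref{lem:alt} gives $\cE\in\cS_\cC$, and by Theorem~\ref{thm:tech} this is the required set $S$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:local}]
Suppose that the statement fails. Then there are sets $E_j$ as in the theorem and points $x_j\in\partial E_j$, with $x_j\to0$, such that $\partial E_j$ is either not smooth near $x_j$ or has second fundamental form larger than $j/|x_j|$ at $x_j$. Since $0\notin F$, we have $r_j=|x_j|>0$. Along a subsequence, $F/r_j$ converges to a regular cone $\cC$, $E_j/r_j\to\cE$, and $x_j/r_j\to x_\infty\in A\setminus O$, with $|x_\infty|=1$.

By Lemma~\ref{lem:alt} and Theorem~\ref{thm:tech}, $\cE$ is either $\cC$ or a set with smooth boundary. In both cases it is a smooth domain near $x_\infty$. We apply Lemma~\ref{lem:limits}$(c)$ in a small ball centred at $x_\infty$. For large $j$, the boundaries of $E_j/r_j$ are then smooth in a fixed neighbourhood of $x_\infty$, with uniformly bounded second fundamental form. This contradicts the choice of $x_j$.
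\end{proof}

\begin{thebibliography}{99}

\bibitem{BFV14} B.~Barrios, A.~Figalli, E.~Valdinoci, \emph{Bootstrap regularity for integro-differential operators and its application to nonlocal minimal surfaces}, Ann. Sc. Norm. Super. Pisa Cl. Sci. (5) 13 (2014).

\bibitem{C20} X.~Cabr\'e, \emph{Calibrations and null-Lagrangians for nonlocal perimeters and an application to the viscosity theory}, Ann. Mat. Pura Appl. 199 (2020).

\bibitem{CC19} X.~Cabr\'e, M.~Cozzi, \emph{A gradient estimate for nonlocal minimal graphs}, Duke Math. J. 168 (2019).

\bibitem{C87} L.~Caffarelli, \emph{A Harnack inequality approach to the regularity of free boundaries. Part I}, Rev. Mat. Iberoamericana 3 (1987).

\bibitem{CRS10} L.~Caffarelli, J.-M.~Roquejoffre, O.~Savin, \emph{Nonlocal minimal surfaces}, Comm. Pure Appl. Math. 63 (2010).

\bibitem{CCF18} M.~P.~Cavalcante, W.~O.~Costa-Filho, \emph{The halfspace theorem for minimal hypersurfaces in regions bounded by minimal cones}, arXiv:1810.03578.

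\bibitem{CM04} T.~H.~Colding, W.~P.~Minicozzi II, \emph{The space of embedded minimal surfaces of fixed genus in a 3-manifold IV}, Ann. of Math. 160 (2004).

\bibitem{C17} M.~Cozzi, \emph{Regularity results and Harnack inequalities for minimizers and solutions of nonlocal problems: a unified approach via fractional De Giorgi classes}, J. Funct. Anal. 272 (2017).

\bibitem{CT26} M.~Cozzi, J.~Thompson, \emph{A half-space theorem for nonlocal minimal surfaces}, arXiv:2604.27628.

\bibitem{DDW18} J.~D\'avila, M.~del Pino, J.~Wei, \emph{Nonlocal $s$-minimal surfaces and Lawson cones}, J. Differential Geom. 109 (2018).

\bibitem{dPW26} M.~del Pino, J.~Wei, \emph{Minimality of the Simons cone and entire minimal graphs for the fractional perimeter}, arXiv:2612.00928.

\bibitem{DKP14} A.~Di Castro, T.~Kuusi, G.~Palatucci, \emph{Nonlocal Harnack inequalities}, J. Funct. Anal. 267 (2014).

\bibitem{DSV25} S.~Dipierro, O.~Savin, E.~Valdinoci, \emph{A strict maximum principle for nonlocal minimal surfaces}, arXiv:2308.01697.

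\bibitem{DSTV26} S.~Dipierro, J.~Serra, R.~Tsiamis, E.~Valdinoci, \emph{Stable $s$-minimal hypersurfaces in dimensions seven and eight}, arXiv:2611.17249.

\bibitem{ES23} N.~Edelen, G.~Sz\'ekelyhidi, \emph{A Liouville-type theorem for cylindrical cones}, arXiv:2301.05967.

\bibitem{FV17} A.~Figalli, E.~Valdinoci, \emph{Regularity and Bernstein-type results for nonlocal minimal surfaces}, J. Reine Angew. Math. 729 (2017).

\bibitem{GQWZ26} C.~Gui, Z.~Qian, J.~Wei, M.~Zhao, \emph{Nonlocal minimal graphs over $\R^7$}, arXiv:2612.30991.

\bibitem{HS85} R.~Hardt, L.~Simon, \emph{Area minimizing hypersurfaces with isolated singularities}, J. Reine Angew. Math. 362 (1985).

\bibitem{HM90} D.~Hoffman, W.~H.~Meeks III, \emph{The strong halfspace theorem for minimal surfaces}, Invent. Math. 101 (1990).

\bibitem{KT26} M.~Kwa\'snicki, J.~Thompson, \emph{Volumetric density estimates for nonlocal minimal surfaces}, arXiv:2605.02176.

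\bibitem{M25} J.~Moy, \emph{$C^{1,\alpha}$ regularity of hypersurfaces of bounded nonlocal mean curvature in Riemannian manifolds}, arXiv:2303.02496.

\bibitem{P26} G.~Palatucci, \emph{A singular Lawson cone minimizing the fractional perimeter in dimension seven}, arXiv:2611.33496.

\bibitem{S21} L.~Simon, \emph{A Liouville-type theorem for stable minimal hypersurfaces}, arXiv:2101.06404.

\bibitem{T26} J.~Thompson, \emph{Stable, $s$-minimal cones in $\R^3$ are flat}, arXiv:2612.44703.

\end{thebibliography}

\end{document}
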